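\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}{Example}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\gd}{\mathfrak{g}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\tdis}{t_{\mathrm{dis}}}
\newcommand{\tdif}{t_{\mathrm{dif}}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\Hm}{H_{\mathrm{mic}}}
\newcommand{\plog}{\ell^{O(1)}}
\newcommand{\mlog}{\ell^{-O(1)}}
\newcommand{\dpi}{\,d\hat\pi}
\DeclareMathOperator{\exc}{exc}
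\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\Var}{Var}
\renewcommand{\phi}{\varphi}

\begin{document}
\title{The Zero-Range process with sublinear rates on arbitrary graphs:\\ mixing time, cutoff, and fast diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Zero-Range process at positive density when the rate increments $r(k+1)-r(k)$ are of order $k^{\alpha-1}$ for some $0<\alpha<1$, the main example being $r(k)=k^\alpha$. We prove that it exhibits cutoff on every growing sequence of connected regular graphs, and more generally for all symmetric jump matrices with polynomial relaxation time. To first order, the mixing time lies between the maximum and the sum of two deterministic times. One is the time a fast diffusion equation on the graph needs to dissolve any initial pile. The other is an explicit multiple of the one-particle relaxation time. On the $d$-dimensional torus, the dominant time changes at $\alpha=1-2/d$. The proof combines an $H^{-1}$ estimate, entropy methods, and a variance bound that holds arbitrarily far from equilibrium.
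\end{abstract}
\tableofcontents

\section{Introduction}
\subsection{Model}
Let $P$ be an irreducible symmetric stochastic matrix on $[n]=\{1,\dots,n\}$, and let $r:\Z_+\to\R_+$ vanish only at $0$. In the Zero-Range process, a site $i$ holding $k$ particles releases one at rate $r(k)$, and this particle moves to $j$ with probability $P(i,j)$. With $m$ particles, this is the Markov chain $(X(t))_{t\ge0}$ on $\Omega=\{x\in\Z_+^n:\sum_ix_i=m\}$ with generator
\[
(\cL f)(x)=\sum_{i,j}r(x_i)P(i,j)\big(f(x-\delta_i+\delta_j)-f(x)\big),
\]
where $\delta_i$ is the indicator of the site $i$. Its reversible law is $\pi(x)\propto\prod_i\prod_{k=1}^{x_i}r(k)^{-1}$. We set
\[
d_x(t)=\dtv\big(\Pb_x(X(t)\in\cdot),\pi\big),\quad
\tmix(x;\epsilon)=\min\{t\ge 0:d_x(t)\le\epsilon\},\quad
\tmix(\epsilon)=\max_{x\in\Omega}\tmix(x;\epsilon).
\]
A sequence of such chains exhibits \emph{cutoff} if $\tmix(\epsilon)/\tmix(1-\epsilon)\to1$ for all $\epsilon\in(0,1)$. We write $\Delta=P-\mathrm{Id}$, and $\lambda$ is the smallest positive eigenvalue of $-\Delta$.

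\paragraph{Previous works.}
On the complete graph, cutoff was proved by Merle and Salez \cite{MS} for constant rates, by Hermon and Salez \cite{HS20} for bounded monotone rates, and by Tran \cite{Tran} for unbounded monotone rates of at most linear growth with $\sum_{k\le m}1/r(k)\gg\log n$. The last paper is our starting point. It also determines the order of the Poincar\'e constant in any geometry, through the comparison principle of \cite{HS19}, but its mixing results concern the complete graph only.

Less is known about mixing in other geometries. For constant rates, cutoff on the cycle follows from Lacoin's work \cite{Lacoin}, the order of the mixing time on expanders is found in \cite{HS19}, and the problem of tori of higher dimension is raised in \cite{MS}. Spectral gaps on lattices were obtained by Morris \cite{Morris} for constant rates and by Nagahata \cite{Nagahata} for $r(k)=k^\alpha$. For the exclusion process, cutoff was recently proved on tori by Chen \cite{Chen} and by Hermon, Kozma and Salez \cite{HKS}. The latter work under a general heat kernel condition, which does not cover expanders or hypercubes. The link between the rates $k^\alpha$ and the fast diffusion equation is discussed in \cite{HJV}. For the role of Sobolev inequalities and of the exponent $1-2/d$ in that equation, see \cite{Vazquez} and, on graphs, \cite{BHSW}.

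\subsection{Main results}
Fix $\alpha\in(0,1)$ and $C_0\ge1$. We assume that the increments $a(k):=r(k+1)-r(k)$ satisfy
\begin{equation}\label{rates}
C_0^{-1}(k+1)^{\alpha-1}\le a(k)\le C_0(k+1)^{\alpha-1},\qquad k\in\Z_+.
\end{equation}
The function $r$ is fixed, while $m$ and $P$ depend on $n$. We work in the regime
\begin{equation}\label{regime}
n\to\infty,\qquad C_0^{-1}\le\rho:=\frac mn\le C_0,\qquad\lambda\ge n^{-C_0}.
\end{equation}
The condition on $\lambda$ holds, with an absolute exponent, for simple random walk on any connected regular graph. It also holds on any connected graph if each edge is crossed with probability one over the maximal degree. Nothing else is assumed about the geometry. The letters $c,C$ denote positive \emph{dimension-free} constants, which depend only on $r,\alpha,C_0$.

We now define two times. Write $\av g=\frac1n\sum_ig_i$ for $g\in\R^n$, and apply functions to vectors coordinatewise. Extend $r$ to $\R_+$ by linear interpolation. For $x\in\Omega$, let $u$ solve the discrete \emph{fast diffusion equation}
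\begin{equation}\label{fde}
u'(t)=\Delta\,r(u(t)),\qquad u(0)=x.
\end{equation}
Then $u\ge0$, $\av u=\rho$, and $\av{u^{1+\alpha}}$ is non-increasing. The \emph{dissolution time} is
\[
\tdis:=\max_{x\in\Omega}\ \inf\big\{t\ge0:\av{u(t)^{1+\alpha}}\le\log\log n\big\}.
\]
For $z>0$, let $\nu^z$ be the law on $\Z_+$ with $\nu^z(k)\propto z^k/(r(1)\cdots r(k))$. Let $\phi(s)$ be the value of $z$ for which its mean is $s$. The \emph{diffusion time} is
\[
\tdif:=\frac{\log n}{2D\lambda},\qquad D:=\phi'(\rho).
\]

\begin{theorem}[Main result]\label{main}
Assume \eqref{rates} and \eqref{regime}. For fixed $\epsilon\in(0,1)$,
\begin{equation}\label{sandwich}
(1-o(1))\max(\tdis,\tdif)\le\tmix(\epsilon)\le(1+o(1))(\tdis+\tdif).
\end{equation}
Moreover, for fixed $\epsilon\in(0,1/2)$,
\begin{equation}\label{window}
\max_{x\in\Omega}\big\{\tmix(x;\epsilon)-\tmix(x;1-\epsilon)\big\}=o(\tdis+\tdif).
\end{equation}
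\end{theorem}

The left side of \eqref{window} is at least $\tmix(\epsilon)-\tmix(1-\epsilon)$, so we obtain the following.

\begin{corollary}[Cutoff in arbitrary geometry]
Under \eqref{rates} and \eqref{regime}, the Zero-Range process exhibits cutoff. In particular, it does so on every sequence of connected regular graphs whose sizes diverge.
\end{corollary}

Unless $\tdis$ and $\tdif$ are of the same order, \eqref{sandwich} also identifies the cutoff time.

\begin{example}[Rapidly mixing graphs]\label{ex1}
If $1/\lambda=o(n^{1-\alpha}/\log n)$, as on hypercubes and expanders, then cutoff occurs at time $\tdis$. On expanders, $\tdis=\Theta(n^{1-\alpha})$.
\end{example}

\begin{example}[Phase transition on the torus]\label{ex2}
Let $P$ be simple random walk on $(\Z/L\Z)^d$, with $d$ fixed. If $\alpha>1-2/d$, cutoff occurs at time
\[
\frac{d^2L^2\log L}{4\pi^2\phi'(\rho)}.
\]
If $\alpha<1-2/d$, it occurs at time $\tdis=\Theta(L^{d(1-\alpha)})$. If $\alpha=1-2/d$, it occurs at a time of order $L^2\log L$.
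\end{example}

Both examples are verified at the end of the paper. We point out two limits of the theorem. Condition \eqref{rates} contains the main example of \cite{Tran}, but it is narrower than the assumptions made there. And when $\tdis$ and $\tdif$ are comparable, we prove cutoff but locate it only within a factor of two.

\paragraph{Heuristics.}
Tall piles follow \eqref{fde} and survive until time $\tdis$. After that, the slowest mode of the density decays at rate $D\lambda$. It remains visible until its amplitude is $n^{-1/2}$, which takes time at most $\tdif$.

Two observations remove the need for geometric assumptions. First, piles can be placed anywhere, so the mixing time dominates a Sobolev constant $S$ of the graph. Either $S$ is much larger than $1/\lambda$, and the second phase is negligible, or the graph has only polylogarithmically many slow modes, and can be coarse-grained. Second, in the latter case the amplitudes of these modes are concentrated at scale $n^{-1/2+o(1)}$, even while piles are present (Proposition \ref{variance}). This gives cutoff without any need to compute the amplitudes.

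\section{Lower bound by the dissolution time}
\subsection{Preliminaries}
\paragraph{Notation.}
Set
\[
\ell=\log n,\qquad\omega=\log\log n,\qquad p=1+\alpha,\qquad T=\tdis+\tdif.
\]
Errors of size $o(T)$ do not affect Theorem \ref{main}, and we always take $n$ large. We write $\plog$ for a quantity at most $\ell^C$, and $\mlog$ for one in $[\ell^{-C},1]$. A quantity is \emph{negligible} if it is $O(n^{-A})$ for every $A$. An event is \emph{overwhelming} if its complement has negligible probability.

For $g,h\in\R^n$, let $\|g\|_q=\av{|g|^q}^{1/q}$, $\var(g)=\|g-\av g\|_2^2$, $e(g,h)=-\av{g\Delta h}$ and $e(g)=e(g,g)$. Thus $\lambda\var(g)\le e(g)\le\|\Delta g\|_2^2/\lambda$. We call $g$ centered if $\av g=0$. The heat kernel is $Q_t=e^{t\Delta}$.

\paragraph{Monotone coupling.}
Since $r$ is non-decreasing, processes with different initial states, and possibly different numbers of particles, can be driven by the same Poisson clocks so that the coordinatewise order is preserved. If $Y\le Y+Z$ are two such processes, a particle of $Z$ leaves $i$ at rate $r(Y_i+Z_i)-r(Y_i)$ and moves according to $P$. When $Z=\delta_I$, we call $I$ a \emph{tagged particle}, as in \cite{HS20,Tran}. Given the trajectory of $Y$, it is a walk that jumps from $i$ at rate $a(Y_i(t))$.

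\paragraph{Product measures.}
Each $(\nu^z)^{\otimes n}$ is stationary for the dynamics on $\Z_+^n$. Write $\nu_s=\nu^{\phi(s)}$, so that $r$ has mean $\phi(s)$ under $\nu_s$. The following standard facts hold uniformly for $s$ in compact subsets of $(0,\infty)$; see \cite[Chapter 2 and Appendix 2]{KL}. The law $\nu_s$ has exponential moments of all orders, and $\phi$ is smooth with $\phi'>0$. By the local limit theorem, a sum of $b$ independent variables of law $\nu_s$ takes each value with probability at most $C/\sqrt b$. It takes the value $sb$, if this is an integer, with probability at least $c/\sqrt b$.

Since $\pi$ is $\nu_\rho^{\otimes n}$ conditioned on the sum, we deduce
\begin{equation}\label{equil}
\pi(x_1=k)\le C\nu_\rho(k),\qquad\E_\pi\av{X^p}\le C,\qquad
\E_\pi\av{\psi X}^2=\frac{\Var_\pi(X_1)}{n-1}\le\frac Cn.
\end{equation}
Here $\psi$ is centered with $\|\psi\|_2=1$, and the equality follows from exchangeability.

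\paragraph{Removing a particle.}
We use the representation of Hermon and Salez \cite{HS19}. For a configuration $y$ of $m-1$ particles, the number $\hat\pi(y):=n\,r(y_i+1)\pi(y+\delta_i)$ does not depend on $i$. The measure $\hat\pi$ is stationary for the process with $m-1$ particles. For $f:\Omega\to\R$, define $f^y\in\R^n$ by $f^y_i=f(y+\delta_i)$.

By a \emph{density} we mean a probability density $f$ with respect to $\pi$. We write $\E_f$ for the expectation under $f\pi$, and $f_t=e^{t\cL}f$. For any $\R^n$-valued function $h$,
\begin{equation}\label{palm}
\int\av{f^yh(y)}\dpi=\E_f\sum_ir(X_i)\,h_i(X-\delta_i).
\end{equation}
In particular, $\int\av{f^y}\dpi\le Cn$. The Dirichlet form of $\sqrt f$ equals $\cI(f):=\int e(\sqrt{f^y})\dpi$. The entropy $H(f):=\E_f\log f$ satisfies
\begin{equation}\label{entropy}
H(f)\le\log\frac1{\min\pi}\le Cn\ell,\qquad\frac d{dt}H(f_t)\le-4\cI(f_t).
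\end{equation}

\subsection{Elementary functional inequalities}
For $\beta\in(0,1)$, let $S_\beta$ be the best constant in the Sobolev inequality
\[
\|g\|_{2/\beta}^2\le S_\beta\big(e(g)+\lambda\|g\|_2^2\big),\qquad g\in\R^n,
\]
and let $S=S_\alpha$. For centered $g$ we have $\|g\|_{2/\beta}^2\le2S_\beta e(g)$. Testing with $g=\delta_i$ and comparing norms gives
\begin{equation}\label{Scrude}
n^{1-\beta}/3\le S_\beta\le n^{1-\beta}/\lambda.
\end{equation}
Let $G$ be the matrix that inverts $-\Delta$ on centered vectors and kills constants. Set $\|w\|_{-1}^2=\av{w\,Gw}$ and $\gd_i=G(i,i)$.

\begin{lemma}[Consequences of the Sobolev inequality]\label{sob}
\leavevmode
\begin{enumerate}
\item For $w\ge0$, $\|w\|_{-1}^2\le2S\av w^{1-\alpha}\av{w^p}$. In particular, $0\le\gd_i\le2Sn^{\alpha-1}$.
\item For centered $g$ and $s>0$, $\|g\|_2^2\le s\,e(g)+(2S/s)^{1/(1-\alpha)}\|g\|_1^2$.
\item For $t>0$ and $i,j\in[n]$, $nQ_t(i,j)\le1+C(S/t)^{1/(1-\alpha)}$.
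\end{enumerate}
\end{lemma}
\begin{proof}
By duality, $\|w\|_{-1}^2\le2S\|w\|_{2/(2-\alpha)}^2$. H\"older's inequality then gives the first claim, and $w=\delta_i$ gives the bound on $\gd_i$. For centered $g$, H\"older's inequality also gives
\[
\|g\|_2^{2(2-\alpha)}\le2S\,e(g)\,\|g\|_1^{2(1-\alpha)},
\]
which implies the second claim. The third is Nash's argument \cite{DSC}. For $g=nQ_t(i,\cdot)-1$, the last display yields $\frac d{dt}\|g\|_2^2\le-c\|g\|_2^{2(2-\alpha)}/S$. Hence $\|g\|_2^2\le C(S/t)^{1/(1-\alpha)}$, and we conclude by Cauchy--Schwarz from $Q_t=Q_{t/2}^2$.
\end{proof}

\begin{lemma}[Dissolution time and Sobolev constants]\label{ST}
We have $S=O(T)$. Conversely, for fixed $0<\beta\le2\alpha/p$,
\[
\tdis=\begin{cases}O(S_\beta)&\text{if }\beta<\alpha,\\ O(S\ell)&\text{if }\beta=\alpha,\\ O(S_\beta\,n^{\beta-\alpha})&\text{if }\beta>\alpha.\end{cases}
\]
In particular, $T\le n^C$.
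\end{lemma}
\begin{proof}
Let $g\ge0$ attain $S$, with $\|g\|_{2/\alpha}=1$. Its Euler--Lagrange equation is $S(\lambda g-\Delta g)=g^{2/\alpha-1}$. Put $z=g^{2/\alpha}$ and $Y=\av{z^p}$. Then $\av z=1$ and $\Delta(g^2)\ge2g\Delta g\ge-2z/S$. Let $C_1$ be a large constant.

Suppose that $Y\ge C_1\omega$. Solve \eqref{fde} from some $x\in\Omega$ with $x\ge\lfloor\rho z\rfloor$, and set $h(t)=\av{z^\alpha u(t)}$. Then $h(0)\ge\rho Y-1\ge\rho Y/2$. Using $r(u)\le Cu^\alpha$ and H\"older's inequality,
\[
h'=\av{r(u)\Delta(g^2)}\ge-\frac CS\av{zu^\alpha}\ge-\frac CS\,h^\alpha Y^{1-\alpha}.
\]
So $h(t)\ge\rho Y/4$ for $t\le cS$. Since $h\le Y^{\alpha/p}\av{u^p}^{1/p}$, we get $\av{u^p}\ge(\rho/4)^pY>\omega$ at these times. Thus $\tdis\ge cS$.

Suppose instead that $Y<C_1\omega$. We have $1=\av z\le\av{g^2}^\alpha Y^{1-\alpha}$ and $S\lambda\av{g^2}\le1$. Hence $S\le Y^{(1-\alpha)/\alpha}/\lambda=o(\tdif)$.

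For the converse, let $u$ be any solution and $U=\av{u^p}$. We have $U'=-p\,e(u^\alpha,r(u))\le-c\,e(r(u))$, because $r'(s)\le Cs^{\alpha-1}$. Interpolating $\|u\|_p$ between $\|u\|_1=\rho$ and $\|u\|_{2\alpha/\beta}$, and using $\av{r(u)}\le C$,
\[
U^{2-\beta/\alpha}\le C\|u^\alpha\|_{2/\beta}^2\le C\big(1+\|r(u)\|_{2/\beta}^2\big)\le C\big(1+S_\beta\,e(r(u))\big).
\]
So $U'\le-cU^{2-\beta/\alpha}/S_\beta$ while $U\ge\omega$. We integrate this from $U(0)\le Cn^\alpha$.
\end{proof}

\subsection{Proof of the lower bound}
We compare $X$ with $u$ in the norm $\|\cdot\|_{-1}$, a classical device in hydrodynamic limits \cite{CY,FS}. No local equilibrium estimate is needed here, since we only track tall piles.

\begin{lemma}[Drift of the $H^{-1}$ norm]\label{drift}
Suppose that the particles of a process $Z$ jump from $i$ to $j$ at rate $F_iP(i,j)$. For fixed $w\in\R^n$, the drift of $\|Z-w\|_{-1}^2-\av{\gd Z}$ is
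\[
-2\big\langle F\,(Z-w-\av{Z-w})\big\rangle+2(1-1/n)\av F.
\]
\end{lemma}
\begin{proof}
Let $v=G(Z-w)$. A jump from $i$ to $j$ changes the quantity by $\frac2n\big(v_j-v_i+G(i,i)-G(j,i)\big)$. Sum against $F_iP(i,j)$ and use $(\Delta G)(i,j)=1/n-\mathbf 1_{i=j}$.
\end{proof}

Start $X$ and $u$ from the same $x\in\Omega$, and let $\Xi=\av{(X-u)(r(X)-r(u))}\ge0$. If $s\ge2s'+1$, then $(s-s')(r(s)-r(s'))\ge cs^p$. Therefore
\begin{equation}\label{twoway}
\av{X^p}\le C(1+\av{u^p}+\Xi),\qquad\av{u^p}\le C(1+\av{X^p}+\Xi).
\end{equation}

\begin{proposition}[Comparison with fast diffusion]\label{lln}
For any $x\in\Omega$ and $\delta\in(0,1)$, every interval of length $\delta T$ in $[0,5T]$ contains a time $t$ with $\E_x\Xi(t)\le C/\delta$.
\end{proposition}
\begin{proof}
By Lemma \ref{drift} and \eqref{fde}, the drift of $\|X-u\|_{-1}^2-\av{\gd X}$ is at most $-2\Xi+2\av{r(X)}\le-2\Xi+C$. Hence
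\[
2\int_0^{5T}\E_x\Xi(t)\,dt\le CT+\rho\max_i\gd_i\le CT,
\]
by Lemmas \ref{sob} and \ref{ST}.
\end{proof}

\begin{proof}[Proof that $\tmix(\epsilon)\ge\tdis-o(T)$]
Fix $\delta\in(0,1)$. We may assume $\tdis>\delta T$. Let $x$ attain $\tdis$, and take $t\in(\tdis-\delta T,\tdis)$ from Proposition \ref{lln}. Then $\av{u(t)^p}>\omega$, so $\av{X(t)^p}\to\infty$ in probability by \eqref{twoway}. In view of \eqref{equil}, $d_x(t)\to1$.
\end{proof}

\section{Upper bound on the mixing time}
The \emph{excess} of $x$ above the level $K$ is $\exc_K(x)=\av{(x-K)_+}$. Note that $\exc_K(x)\le K^{-\alpha}\av{x^p}$. Set
\[
K_1=\lceil\ell^{p}\rceil,\qquad K_2=\big\lceil\ell^{6/(\alpha(1-\alpha))}\big\rceil.
\]
We call $x$ \emph{liquid} if $\|x\|_\infty\le30K_2$ and $\exc_{3K_1}(x)\le\omega^2K_1^{-\alpha}$. This section establishes two statements.

\begin{proposition}[Dissolution]\label{dissolution}
There is a time $s=o(T)$ such that $\Pb_x(X(s)\text{ is liquid})\to1$, uniformly over $x\in\Omega$ with $\av{x^p}\le\omega^2$.
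\end{proposition}

\begin{proposition}[Convergence from a liquid state]\label{liquid}
There is a time $s\le\tdif+o(T)$ such that $d_x(s)\to0$, uniformly over liquid $x$.
\end{proposition}

\begin{proof}[Proof of the upper bound in Theorem \ref{main}]
Fix $\delta\in(0,1)$ and $x\in\Omega$. Take $t\in[\tdis,\tdis+\delta T]$ from Proposition \ref{lln}. By \eqref{twoway}, $\av{X(t)^p}\le\omega^2$ with probability $1-o(1)$. The two propositions and the Markov property give $\tmix(x;\epsilon)\le T+\delta T+o(T)$, uniformly in $x$.
\end{proof}

Proposition \ref{dissolution} is proved in Subsection \ref{s:dis}, and Proposition \ref{liquid} in the three subsections that follow it.

\subsection{Dissolution}\label{s:dis}
For integers $1\le d\le K$, we have
\begin{equation}\label{tail}
\nu^{r(K)}\big(\{k:|k-K|\ge d\}\big)\le2e^{-cd(d-1)/K}.
\end{equation}
Indeed, for $k\ge K$, the ratio of the weights of $k+d$ and $k$ is at most $\prod_{j=1}^dr(K)/r(K+j)$. For $d\le k\le K$, the ratio of the weights of $k-d$ and $k$ is at most $\prod_{j=0}^{d-1}r(K-j)/r(K)$. By \eqref{rates}, the factor of index $j$ in either product is at most $e^{-cj/K}$.

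\begin{lemma}[Stability of the excess]\label{stability}
Let $K\in[K_1,n]$ be an integer and $x\in\Omega$. With overwhelming $\Pb_x$-probability, $\exc_{3K}(X(t))\le\exc_K(x)$ for all $t\le5T$.
\end{lemma}
\begin{proof}
Let $Y$ be the stationary process with independent marginals $\nu^{r(2K)}$. Couple it with $X$ and with a process $Y+Z$ such that $Z(0)=(x-K)_+$. By \eqref{tail}, the event $K\le Y(0)\le3K$ is overwhelming. On it, $X\le Y+Z$ at all times. The expected number of exits of $Y$ from $\{\|\cdot\|_\infty\le3K\}$ before time $5T$ is at most $5Tn\,r(3K)\,\nu^{r(2K)}(3K)$, which is negligible. When there is no exit, $\exc_{3K}(X)\le\av Z=\exc_K(x)$.
\end{proof}

Next we halve the excess, at the price of a small increase of the level. Set
\[
d=\lceil K_2/\ell\rceil,\qquad\mu_0=\omega^2K_2^{-\alpha},\qquad\theta=2S\mu_0^{1-\alpha},\qquad s_0=\theta\ell^3.
\]
Then $d^\alpha\ge\ell^5$ and $s_0\le2S\omega^2\ell^{-3}$.

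\begin{lemma}[Halving the excess]\label{halving}
Let $K\in[K_2,10K_2]$ be an integer, and suppose that $\mu:=\exc_K(x)\le\mu_0$. Let $\sigma$ be an independent uniform time in $[s_0,2s_0]$. There is an overwhelming event $\cG$ on which $\exc_{K+3d}(X(\sigma))\le\mu$, and such that
\[
\E_x\big[\exc_{K+3d}(X(\sigma))\mathbf 1_\cG\big]\le\mu/2.
\]
\end{lemma}
\begin{proof}
Use the previous coupling, now with marginals $\nu^{r(K+d)}$ for $Y$. By \eqref{tail}, the event $\cG_t=\{K\le Y(t)\le K+2d\}$ is overwhelming. On $\cG=\cG_0\cap\cG_\sigma$,
\[
\exc_{K+3d}(X(\sigma))\le\av{(Z(\sigma)-d)_+}\le\mu.
\]
It remains to bound the mean of the middle term.

Let $F=r(Y+Z)-r(Y)\le CZ$, and define
\[
R(t)=\E\av{FZ},\qquad q(t)=\E\big[\|Z\|_{-1}^2-\av{\gd Z}\big].
\]
Lemma \ref{drift} with $w=0$ and Lemma \ref{sob} give
\begin{equation}\label{q}
q'\le-2R+C\mu,\qquad-\theta\mu\le q\le\theta\,\E\av{Z^p}.
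\end{equation}
On $\cG_t$, each site with $Z_i\ge d$ has $F_i\ge cZ_i(K_2+Z_i)^{\alpha-1}\ge cZ_i^\alpha/\ell$. Off $\cG_t$, we use $\av{Z^p}\le m^\alpha\mu$. Thus
\begin{equation}\label{Zp}
\E\av{Z^p\mathbf 1_{Z\ge d}}\le C\ell R+\mu.
\end{equation}
It follows that $q\le\theta(C\ell R+2d^\alpha\mu)$, and so $q'\le-cq/(\theta\ell)+Cd^\alpha\mu/\ell$. As $q(0)\le\theta m^\alpha\mu$, Gronwall's lemma gives $q(s_0)\le C\theta d^\alpha\mu$. Integrating \eqref{q} over $[s_0,2s_0]$ now yields $\E R(\sigma)\le Cd^\alpha\mu/\ell^3$. By \eqref{Zp}, $\E\av{(Z(\sigma)-d)_+}\le C\mu/\ell^2\le\mu/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dissolution}]
Let $J=\lceil2\log_2n\rceil$ and $s=2Js_0$. Then $s=o(S)=o(T)$ and $K_2+3Jd\le10K_2$. Since $\exc_{K_2}(x)\le\mu_0$, we can apply Lemma \ref{halving} $J$ times in succession. At a random time before $s$, the excess above $10K_2$ then has mean $O(n^{-2})$. A nonzero excess is at least $1/n$, so it vanishes with probability $1-O(1/n)$. By Lemma \ref{stability}, $\|X(s)\|_\infty\le30K_2$ with probability $1-o(1)$. The other condition for being liquid follows from Lemma \ref{stability} with $K=K_1$.
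\end{proof}

\subsection{Truncating the rates}\label{s:trunc}
Define modified rates $\tilde r$ by $\tilde r(0)=0$ and the increments $\tilde a(k)=a(\min(k,90K_2))$. For some $1\le\kappa\le\plog$,
\begin{equation}\label{modified}
\max\big(\kappa^{-1},\,c(1+k)^{\alpha-1}\big)\le\tilde a(k)\le C.
\end{equation}
By Lemma \ref{stability}, if $\|x\|_\infty\le30K_2$, the original and modified processes started from $x$ coincide up to time $5T$ with overwhelming probability.

By \eqref{modified}, the normalizing constants of the modified laws $\nu^z$ converge to the original ones, locally uniformly in $z\in\mathbb C$. So the facts on product measures remain true uniformly in $n$, and $D$ changes by a factor $1+o(1)$. The two stationary laws are proportional on $\{\|x\|_\infty\le90K_2\}$. This set is overwhelming for both by \eqref{equil}, so their distance is negligible.

\emph{Until the end of Section \ref{s:lower}, we work with the modified rates and omit the tildes.}

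We use the following result of Salez, Tikhomirov and Youssef \cite[Section 1.4]{STY}, which builds on \cite{HS21}. Consider the Zero-Range process with $k$ particles on $b$ sites, uniform destinations, and increments in $[a_-,a_+]\subset(0,\infty)$. The entropy of any density is at most
\[
\frac{40a_+}{a_-^2}\log\frac{a_+kb}{a_-}
\]
times the Dirichlet form of its square root. For our rates and all $k\le m$, $b\le n$, this constant is at most $\Lambda:=C\kappa^2\ell$. In particular,
\begin{equation}\label{lsi}
H(f)\le\Lambda\int\var(\sqrt{f^y})\dpi\le\frac\Lambda\lambda\,\cI(f).
\end{equation}

\begin{lemma}[Large Sobolev constant]\label{large}
If $S>\Lambda\ell^2/\lambda$, then Proposition \ref{liquid} holds with $s=o(T)$. Moreover, $\tdif=o(T)$.
\end{lemma}
\begin{proof}
Take $s=\Lambda\ell/\lambda$. By \eqref{entropy} and \eqref{lsi}, $H(f_s)\le C\ell n^{-3}$ for every density $f$, and Pinsker's inequality applies. Both $s$ and $\tdif$ are $O(S/\ell)=o(T)$.
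\end{proof}

By passing to subsequences, we may treat this case and its complement separately. For the rest of the section, we assume
\begin{equation}\label{small}
S\le\Lambda\ell^2/\lambda.
\end{equation}
Then $T\le\plog/\lambda$ by Lemma \ref{ST}. By Lemma \ref{sob},
\begin{equation}\label{heat}
\max_{i,j}nQ_t(i,j)\le\plog\qquad\text{whenever }t=\mlog/\lambda.
\end{equation}
Let $(\psi_k)$ be an orthonormal eigenbasis of $-\Delta$ for $\|\cdot\|_2$, with eigenvalues $(\lambda_k)$. We call $\psi_k$ a \emph{slow mode} if $0<\lambda_k\le\lambda\ell$. Since $nQ_t(i,i)=\sum_ke^{-t\lambda_k}\psi_k(i)^2$, we can fix $\Psi$ with $\ell\le\Psi\le\plog$ such that
\begin{equation}\label{slow}
\sum_{k\text{ slow}}\psi_k(i)^2\le\Psi^2\qquad\text{for all }i\in[n].
\end{equation}

\subsection{Entropy contraction via a tagged particle}
Call a configuration \emph{good} if its excess above $9K_1$ is at most $\omega^2K_1^{-\alpha}$. Call a density $f$ \emph{tame} if $f\le2g_t$ for some $t\le3T$ and some density $g$ supported on liquid states. If $f$ is tame and $t\le T$, then good configurations are overwhelming under $f_t\pi$, by Lemma \ref{stability}.

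\begin{proposition}[Quick gain of any power of $\ell$]\label{contraction}
For each fixed $A$, there is a time $s=o(T)$ such that every tame density satisfies $H(f_s)\le\ell^{-A}H(f)+1/n$.
\end{proposition}
\begin{proof}
In the spirit of Bakry and \'Emery \cite{BE}, we differentiate a functional of Fisher information type. Let $b^2=c_1\lambda/\kappa$, where $c_1$ is a small constant. For $v\in\R_+^n$, define
\[
M(v)=\sqrt{b^2\av v^2+e(v)},\qquad N(v)=M(v)-b\av v,\qquad\Phi(t)=b\int N(f_t^y)\dpi.
\]
The function $N$ is convex, and $N^2\le NM\le e(v)$. In particular, $N\le\sqrt{2n}\,\av v$, so $\Phi(0)\le Cn^{3/2}$.

\emph{Step 1: $\Phi$ controls the entropy.} We have
\[
bN=\frac{b\,e(v)}{M+b\av v}\ge\frac13\min\Big(\frac{e(v)}{\av v},\,b^2\av v\Big),\qquad
\var(\sqrt v)\le\min\Big(\frac{e(v)}{\lambda\av v},\,\av v\Big).
\]
Since $b^2\le\lambda$, \eqref{lsi} gives
\begin{equation}\label{HPhi}
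H(f_t)\le3\Lambda\Phi(t)/b^2\le\plog\,\Phi(t)/\lambda.
\end{equation}

\emph{Step 2: dissipation of $\Phi$.} Splitting $r(y_i+1)=r(y_i)+a(y_i)$ shows that $v(y)=f_t^y$ solves
\[
\partial_tv=\cL v+a(y)\Delta v,
\]
where $\cL$ acts on the variable $y$. The term $\cL v$ contributes at most $0$ to $\Phi'$, because $N$ is convex and $\hat\pi$ is stationary. Write $a=a(y)$ and $\cD=\av{a(\Delta v)^2}$. The derivative of $N$ in the direction $a\Delta v$ is
\[
\frac{b^2\av v\av{a\Delta v}-\cD}M-b\av{a\Delta v}=-\frac{\cD+bN\av{a\Delta v}}M.
\]
By \eqref{modified}, $|\av{a\Delta v}|\le C\sqrt\cD$ and $N^2\le e(v)\le\kappa\cD/\lambda$. For small $c_1$, we conclude that
\begin{equation}\label{Phi}
\Phi'\le-\frac b2\int\frac\cD M\dpi.
\end{equation}

\emph{Step 3: smoothing.} For $s_1>0$, we have $\|\Delta v\|_2^2\ge2e(v)/s_1-\var(v)/s_1^2$. By Cauchy--Schwarz,
\[
\|v-\av v\|_1^2\le16\av v\var(\sqrt v)\le16\av v\,e(\sqrt v)/\lambda.
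\]
Apply Lemma \ref{sob}(2) to $v-\av v$ with parameter $s_1=1/(2\kappa\lambda\ell^2)$. Using \eqref{small}, we get
\[
\cD\ge\|\Delta v\|_2^2/\kappa\ge2\lambda\ell^2e(v)-\plog\lambda\av v\,e(\sqrt v).
\]
Since $e(v)/M\ge N$ and $b\av v\le M$, \eqref{Phi} becomes $\Phi'\le-\lambda\ell^2\Phi+\plog\lambda\,\cI(f_t)$. By \eqref{entropy}, up to a negligible term,
\begin{equation}\label{smooth}
\Phi(1/\lambda)\le\plog\lambda H(f).
\end{equation}

\emph{Step 4: decay.} Let $y$ be good and $g=v-\av v$. By \eqref{modified} and H\"older's inequality,
\[
\av{g^2/a}\le CK_1^{1-\alpha}\|g\|_2^2+C\exc_{9K_1}(y)^{1-\alpha}\|g\|_{2/\alpha}^2\le\frac{e(v)}\gamma,
\]
where
\[
\frac1\gamma:=\frac{C\ell^{1-\alpha^2}}\lambda+CS\big(\omega^2K_1^{-\alpha}\big)^{1-\alpha}\le\ell^{-c}\,T.
\]
As $e(v)^2=\av{g\Delta v}^2\le\av{g^2/a}\,\cD$, we obtain $\cD\ge\gamma e(v)$. Removing a particle from a good configuration leaves it good. So, by \eqref{palm} and $N\le\sqrt{2n}\av v$, the remaining $y$ contribute a negligible amount $\eta$ to $\Phi$. Therefore $\Phi'\le-\frac\gamma2(\Phi-\eta)$ on $(0,T]$.

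We combine this with \eqref{HPhi} and \eqref{smooth}, and take $s=1/\lambda+C_A\omega/\gamma$ with $C_A$ large.
\end{proof}

\subsection{Coarse-graining}
We split the entropy into a microscopic and a macroscopic part, following the two-scale approach of \cite{LY,GOVW}. A general graph has no boxes, so we first construct a substitute. Given a partition of $[n]$ into \emph{cells}, let $\Pi$ be the operator that averages a vector over each cell.

\begin{lemma}[Construction of cells]\label{cells}
Let $\tau=\mlog/\lambda$. There is a partition whose cells all have size at least $n\mlog$, and such that $\|g-\Pi g\|_2^2\le C\tau e(g)$ for all $g\in\R^n$.
\end{lemma}
\begin{proof}
Let $h_i=nQ_\tau(i,\cdot)$, so that $(Q_\tau g)_i=\av{h_ig}$. For $\sigma>0$, set $\eta_i=\sum_jQ_\sigma(i,j)\|h_i-h_j\|_2^2$. Then
\[
\av\eta=2\sum_ke^{-2\tau\lambda_k}(1-e^{-\sigma\lambda_k})\le\frac{2\sigma}\tau\operatorname{tr}Q_\tau.
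\]
By \eqref{heat}, we can choose $\sigma=\mlog/\lambda$ so that $\av\eta\le\tau\lambda$. The set $\{j:\|h_i-h_j\|_2^2\le2\eta_i\}$ has $Q_\sigma(i,\cdot)$-mass at least $1/2$, hence size at least $n\mlog$. With positive probability, a uniform sample of $J\le\plog$ sites meets all these $n$ sets. Fix such a sample, and assign to each $i$ a sampled site $\chi(i)$ in its set.

Let $g$ be centered, and put $\bar g_i=(Q_\tau g)_{\chi(i)}$. Then
\[
\|g-\bar g\|_2\le\|g-Q_\tau g\|_2+\sqrt{2\av\eta}\,\|g\|_2\le3\sqrt{\tau e(g)}.
\]
Our cells are the fibers of $\chi$, except that the fibers of size less than $\beta n/J$ are merged into the largest one, where $\beta<1$. Their union $U$ has size at most $\beta n$. Redefine $\bar g$ on $U$ to be its value $z$ on the largest fiber. Since $z^2\le J\|\bar g\|_2^2\le CJe(g)/\lambda$, this increases $\|g-\bar g\|_2^2$ by at most
\[
2\|g\mathbf 1_U\|_2^2+2\beta z^2\le\big(4S\beta^{1-\alpha}+C\beta J/\lambda\big)e(g).
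\]
This is at most $\tau e(g)$ for a suitable $\beta=\mlog$. Finally, $\Pi g$ is the best approximation of $g$ that is constant on cells.
\end{proof}

Let $\Hm(f)=H(f)-H(\E_\pi[f\mid\Pi X])$. Given $\Pi X$, the law $\pi$ is a product of Zero-Range equilibria on the cells. Tensorizing the inequality of \cite{STY} gives
\[
\Hm(f)\le\Lambda\int\|\sqrt{f^y}-\Pi\sqrt{f^y}\|_2^2\dpi\le C\Lambda\tau\,\cI(f).
\]
We fix $\tau$ and the partition once and for all so that $\tau\lambda\to0$ and
\begin{equation}\label{micro}
\Hm(f)\le\frac{\cI(f)}{\lambda\Psi\ell^4}.
\end{equation}

Let $w=\Pi X-\rho$, which is centered, and let $\cF=\{\|w\|_\infty\le\ell^{-2}\}$. Since $\pi\le C\sqrt n\,\nu_\rho^{\otimes n}$, Chernoff's bound gives $\pi(\cF^c)\le e^{-2h_0}$ for some $h_0=n\mlog$. We call a density \emph{flat} if it is at most $2e^{h_0}$. The semigroup preserves flatness, and $\cF$ is overwhelming under any flat density. We write
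\[
\E^\flat[\,\cdot\,]=\E_f[\,\cdot\,\mathbf 1_\cF],\qquad V(f)=n\,\E^\flat\|w\|_2^2,\qquad\phi_0=\phi(\rho).
\]

\begin{lemma}[Two-scale estimates]\label{twoscale}
Let $f$ be a flat density.
\begin{enumerate}
\item $H(f)\le\Hm(f)+\big(\frac D{2\phi_0}+C\ell^{-2}\big)V(f)+\plog$.
\item Let $W=r(X)-\phi(\Pi X)$ or $W=X-\Pi X$. If $\theta\in\R^n$ is a function of $\Pi X$ with $\|\theta\|_\infty\le1$ on $\cF$, then
\[
n\,\E^\flat|\av{\theta W}|\le\Hm(f)+Cn\,\E^\flat\|\theta\|_2^2+\plog.
\]
\item For any symmetric stochastic matrix $Q$, with $e_Q(g)=\av{g(g-Qg)}$,
\[
\frac{D^2}{4\phi_0}\,n\,\E^\flat e_Q(w)\le\int e_Q(\sqrt{f^y})\dpi+\ell^2\Hm(f)+C\ell^{-2}V(f)+\plog.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\mathcal J(s)=\int_\rho^s\log(\phi/\phi_0)$ be the relative entropy of $\nu_s$ with respect to $\nu_\rho$. On the event that $b$ variables sum to $sb$, we have $\nu_\rho^{\otimes b}=e^{-b\mathcal J(s)}\nu_s^{\otimes b}$. There are $\plog$ cells. So, by the local limit theorem, any value $w_0$ taken by $w$ on $\cF$ satisfies
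\begin{equation}\label{profile}
-\log\pi(w=w_0)\le n\av{\mathcal J(\rho+w_0)}+\plog\le\Big(\frac D{2\phi_0}+C\ell^{-2}\Big)n\|w_0\|_2^2+\plog.
\end{equation}
For the other values of $w$, the left side is at most $Cn\ell$. The claim follows, since $\E_\pi[f\mid w=w_0]\le1/\pi(w=w_0)$.

(2) On $\cF$, the law $\pi(\cdot\mid\Pi X)$ is at most $\exp(\plog)$ times the product of the laws $\nu_{(\Pi X)_i}$. Under this product, the $W_i$ are independent, have mean zero, and have uniformly bounded exponential moments. Hence
\[
\log\E_\pi\big[e^{n|\av{\theta W}|}\,\big|\,\Pi X\big]\le Cn\|\theta\|_2^2+\plog.
\]
Apply the entropy inequality conditionally on $\Pi X$, then average.

(3) For any configuration $y$, let $\theta(y)$ be $D/(2\phi_0)$ times the vector $\Pi y-\rho$ truncated to $[-\ell^{-2},\ell^{-2}]$. Let $\zeta=1-e^{-\theta}Qe^\theta$. The inequality
\[
(g_i-g_j)^2\ge g_i^2(1-e^{\theta_j-\theta_i})+g_j^2(1-e^{\theta_i-\theta_j})
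\]
gives $e_Q(g)\ge\av{g^2\zeta}$. Removing a particle changes each coordinate of $\zeta$ by at most $\plog/n$. So \eqref{palm} yields
\[
\int e_Q(\sqrt{f^y})\dpi\ge n\,\E^\flat\av{r(X)\zeta(X)}-\plog.
\]
On $\cF$, we have $\theta=Dw/(2\phi_0)$, $\|\zeta\|_\infty\le C\ell^{-2}$ and $\|\zeta\|_2\le C\|w\|_2$. By part (2) applied to $\ell^{-2}\zeta$, replacing $r(X)$ with $\phi(\rho+w)$ costs at most $\ell^2\Hm(f)+C\ell^{-2}V(f)+\plog$. Finally, a second order expansion on $\cF$ gives
\[
\av{\phi(\rho+w)\zeta}=D\av{w(\theta-Q\theta)}-\phi_0\,e_Q(\theta)+O(\ell^{-2}\|w\|_2^2)
=\frac{D^2}{4\phi_0}e_Q(w)+O(\ell^{-2}\|w\|_2^2).\qedhere
\]
\end{proof}

\begin{corollary}[Entropy decay at the sharp rate]\label{sharp}
If $f$ is flat, then $V(f)\le C\cI(f)/\lambda+\plog$, and
\[
H(f_t)\le2e^{-2D\lambda t}H(f)+\plog\qquad\text{for }t\le\tdif.
\]
\end{corollary}
\begin{proof}
Take $Q(i,j)=1/n$ in Lemma \ref{twoscale}(3), so that $e_Q=\var\le e/\lambda$. With \eqref{micro}, this gives
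\[
V(f)\le(1+C\ell^{-2})\frac{4\phi_0}{D^2\lambda}\cI(f)+\plog.
\]
By Lemma \ref{twoscale}(1), $H(f)\le(1+C\ell^{-2})\frac2{D\lambda}\cI(f)+\plog$. This applies to every $f_t$, and we conclude by \eqref{entropy} and Gronwall's lemma.
\end{proof}

\begin{lemma}[Flattening]\label{flatten}
There is a time $s=o(T)$ with the following property. For any density $f$ supported on liquid states, there is a flat density $g\le2f_s$ with $\dtv(g\pi,f_s\pi)\le2/\ell$.
\end{lemma}
\begin{proof}
By \eqref{entropy} and Proposition \ref{contraction}, we can ensure $H(f_s)\le h_0/\ell$. Under $f_s\pi$, the event $\{\log f_s>h_0\}$ then has probability at most $(H(f_s)+1)/h_0\le2/\ell$. Let $g\pi$ be $f_s\pi$ conditioned on its complement.
\end{proof}

\begin{proof}[Proof of Proposition \ref{liquid}]
By Lemma \ref{large}, we may assume \eqref{small}. Apply Lemma \ref{flatten} to the point mass at $x$, and let $g$ be the resulting density. Since $H(g)\le n+1$, Corollary \ref{sharp} gives $H(g_{\tdif})\le\plog$. The density $g_{\tdif}$ is tame, so Proposition \ref{contraction} brings its entropy to $o(1)$ in a further time $o(T)$. Pinsker's inequality concludes the proof for the modified process. By Subsection \ref{s:trunc}, the result carries over to the original one.
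\end{proof}

\section{Lower bound by the diffusion time}\label{s:lower}
As in Wilson's method \cite{Wilson}, we follow the slowest mode. It is not an eigenfunction of $\cL$, and we control the error by the entropy estimates above.

\begin{proof}[Proof that $\tmix(\epsilon)\ge\tdif-o(T)$]
By Lemma \ref{large}, we may assume \eqref{small}. Let $-\Delta\psi=\lambda\psi$ with $\|\psi\|_2=1$, so that $\|\psi\|_\infty\le\Psi$. Fix $\delta\in(0,1)$ and set $t_1=(1-\delta)\tdif$. Choose $\sigma=\mlog$ with $\sigma\Psi\le\ell^{-3}$ and $n\sigma^2\le h_0/\ell$, and put $\sigma_t=\sigma e^{-D\lambda t}$. Note that $n\sigma_t^2\ge n^\delta\sigma^2$ for $t\le t_1$.

Round the masses that $\rho+\sigma\Pi\psi$ gives to the cells to neighboring integers with sum $m$. Let $f\pi$ be $\pi$ conditioned on these cell counts, and start $X$ from $f\pi$. The first bound in \eqref{equil}, applied within each cell, shows that $\|X(0)\|_\infty\le30K_2$ is overwhelming. So, with overwhelming probability, up to time $t_1$ the process stays below $90K_2$ and agrees with the original one.

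By \eqref{profile}, $\log f\le Cn\sigma^2$. Hence $f$ is flat, and $H(f_t)\le Cn\sigma_t^2$ on $[0,t_1]$ by Corollary \ref{sharp}. Integrating \eqref{entropy} by parts gives
\begin{equation}\label{weighted}
\int_0^{t_1}e^{2D\lambda t}\,\cI(f_t)\,dt\le Cn\sigma^2\ell.
\end{equation}

The drift of $A(t)=\av{\psi X(t)}$ is $-\lambda\av{\psi\,r(X)}=-D\lambda A-\lambda R$, where
\[
R=\av{\psi(r(X)-\phi(\Pi X))}-D\av{\psi(X-\Pi X)}+\av{\psi(\phi(\rho+w)-\phi_0-Dw)}.
\]
We bound the first two terms by Lemma \ref{twoscale}(2), with $\theta=\sigma_t\ell^{-2}\psi$. The third is at most $C\Psi\|w\|_2^2$ in absolute value on $\cF$. Using \eqref{micro} and Corollary \ref{sharp}, for $t\le t_1$,
\[
\E|R(t)|\le\frac{C\ell^2\Hm(f_t)+\plog}{n\sigma_t}+\frac{C\sigma_t}{\ell^2}+\frac{C\Psi V(f_t)}n
\le\frac{C\,\cI(f_t)}{\lambda\ell^3n\sigma_t}+\frac{C\sigma_t}{\ell^2}.
\]
By \eqref{weighted}, $\int_0^{t_1}\lambda e^{D\lambda t}\,\E|R(t)|\,dt\le C\sigma/\ell$.

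The predictable variation of $A$ grows at rate at most $2\lambda\max_ir(X_i)/n$. So the martingale part of $e^{D\lambda t}A(t)$ has variance at most $\plog n^{-\delta}=o(\sigma^2)$ at time $t_1$.

Finally, $A(0)=\sigma\|\Pi\psi\|_2^2+\av{\psi(X-\Pi X)}+o(\sigma)$. Here $\|\Pi\psi\|_2\to1$ by Lemma \ref{cells}. The second term is $o(\sigma)$ in probability, by Lemma \ref{twoscale}(2) and $\Hm(f)=0$.

Altogether, $A(t_1)/\sigma_{t_1}\to1$ in probability. Since $\sigma_{t_1}\sqrt n\to\infty$, \eqref{equil} shows that the law of $X(t_1)$ is at distance $1-o(1)$ from $\pi$. By convexity, $\max_xd_x(t_1)\to1$.
\end{proof}

This completes the proof of \eqref{sandwich}.

\section{The cutoff window}
We return to the original rates and prove \eqref{window}.

\subsection{Variance of linear statistics}
The next bound holds from any initial state and in any geometry. Of \eqref{rates}, it uses only $0\le a\le C$.

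\begin{proposition}[Variance out of equilibrium]\label{variance}
For all $x\in\Omega$, $t\ge0$ and $\psi\in\R^n$,
\[
\Var_x\av{\psi X(t)}\le\frac{C\ell}n\,\|\psi\|_\infty\big(\|\psi\|_\infty+t\|\Delta\psi\|_\infty\big).
\]
\end{proposition}

It rests on the following property of the tagged particle. Write $\Gamma(h)_i=\sum_jP(i,j)(h_j-h_i)^2$.

\begin{lemma}[Response of the tagged particle]\label{response}
Let $I$ be a tagged particle started at $i$ on top of a process $Y$ started at $y$, and let $h_i=\E_{y,i}\,\psi_{I(t)}$. Then, for every $v\in\R_+^n$,
\[
\av{v\,\Gamma(h)}\le C\|\psi\|_\infty^2\,e(\sqrt v)+C\|\psi\|_\infty\|\Delta\psi\|_\infty\big(\av v+t\,e(\sqrt v)\big).
\]
\end{lemma}
\begin{proof}
For a pair of sites, write $\nabla h=h_j-h_i$ and $\bar h=(h_i+h_j)/2$. By symmetry of $P$,
\[
\av{v\Gamma(h)}=\frac1n\sum_{i,j}P(i,j)\,\bar v\,(\nabla h)^2=-2\av{vh\Delta h}-\frac1n\sum_{i,j}P(i,j)\,\bar h\,\nabla v\,\nabla h.
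\]
We have $|\nabla v|\le2\sqrt{\bar v}\,|\nabla\sqrt v|$ and $\|h\|_\infty\le\|\psi\|_\infty$. So the last term is at most $\frac12\av{v\Gamma(h)}+4\|\psi\|_\infty^2e(\sqrt v)$ in absolute value. Hence
\[
\av{v\Gamma(h)}\le8\|\psi\|_\infty^2\,e(\sqrt v)+4\|\psi\|_\infty\av{v|\Delta h|}.
\]

To bound $\av{v|\Delta h|}$, condition on the trajectory of $Y$, whose law does not depend on $i$. Let $a_s=a(Y(t-s))$, and let $\tilde h$ solve
\[
\partial_s\tilde h=a_s\Delta\tilde h,\qquad\tilde h(0)=\psi.
\]
This is the backward equation of $I$, so $h=\E\,\tilde h(t)$. The key point is that $z=\Delta\tilde h$ solves
\[
\partial_sz=\Delta(a_sz),
\]
which is the \emph{forward} equation of a walk that jumps according to $P$ at rates $a_s$. This equation is linear and preserves positivity. Thus $|z(t)|\le\|\Delta\psi\|_\infty\,q$, where $q/n$ is the law at time $t$ of this walk started from the uniform distribution.

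Since $a_s\le C$, this walk is a time change, by a clock of speed at most $C$, of the stationary walk $W$ with generator $\Delta$. So, whatever the trajectory of $Y$,
\[
\av{vq}\le\E\sup_{s\le Ct}g_{W(s)}^2,\qquad g:=\sqrt v.
\]
We finish with the decomposition of Lyons and Zheng \cite{LZ}. Let $t'=Ct$. Let $M$ and $\hat M$ be the Dynkin martingales of $g$ for $W$ and for its time reversal on $[0,t']$. Both have variance $2t'e(g)$ at time $t'$. Away from jump times,
\[
g_{W(s)}=g_{W(0)}+\tfrac12M(s)-\tfrac12\big(\hat M(t')-\hat M(t'-s)\big).
\]
Doob's inequality gives $\av{vq}\le C(\av v+t\,e(\sqrt v))$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{variance}]
For a configuration $z$ with any number of particles, let $U_s(z)=\E_z\sum_i\psi_iX_i(t-s)$. Then $h_s(y)_i:=U_s(y+\delta_i)-U_s(y)$ is the vector of Lemma \ref{response} at time $t-s$. Let $f_s$ be the density of $X(s)$ under $\Pb_x$. Computing the quadratic variation of the martingale $U_s(X(s))$ and using \eqref{palm}, we get
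\[
n^2\Var_x\av{\psi X(t)}=\int_0^t\!\!\int\big\langle f_s^y\,\Gamma(h_s(y))\big\rangle\dpi\,ds.
\]
Apply Lemma \ref{response} with $v=f_s^y$. It remains to recall that $\int\av{f_s^y}\dpi\le Cn$, and that $\int_0^t\cI(f_s)\,ds\le Cn\ell$ by \eqref{entropy}.
\end{proof}

\subsection{Proof of the window estimate}
\begin{proof}[Proof of \eqref{window}]
Fix $\epsilon\in(0,1/2)$ and $\delta\in(0,1)$. Constants may now depend on them, and all estimates are uniform in $x\in\Omega$. Let $t_0=\tmix(x;1-\epsilon)$, which is at most $2T$ by \eqref{sandwich}. For every $t\ge t_0$ and $B\subset\Omega$,
\begin{equation}\label{overlap}
\pi(B)\ge1-\epsilon/2\quad\Longrightarrow\quad\Pb_x(X(t)\in B)\ge\epsilon/2.
\end{equation}
It suffices to show that $d_x(t_0+\delta T+o(T))\to0$.

\emph{Step 1: the piles have dissolved.} Take $t_1\in[t_0,t_0+\delta T]$ from Proposition \ref{lln}. By \eqref{equil}, \eqref{overlap} and Markov's inequality, with positive probability both $\av{X(t_1)^p}$ and $\Xi(t_1)$ are at most $C$. By \eqref{twoway}, the deterministic number $\av{u(t_1)^p}$ is at most $C$. By \eqref{twoway} again, $\av{X(t_1)^p}\le\omega^2$ with probability $1-o(1)$.

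Proposition \ref{dissolution} now gives a time $t_2=t_1+o(T)$ at which $X$ is liquid with probability $1-o(1)$. If \eqref{small} fails, Lemma \ref{large} finishes the proof. We assume \eqref{small} from now on.

\emph{Step 2: the slow modes are small.} Write $z^-$ for the orthogonal projection of $z\in\R^n$ on the span of the slow modes. Let $t\in[t_0,5T]$, and let $\psi_k$ be slow. By Proposition \ref{variance}, \eqref{slow} and $T\le\plog/\lambda$,
\[
\Var_x\av{\psi_kX(t)}\le\plog/n.
\]
By \eqref{equil} and \eqref{overlap}, $|\av{\psi_kX(t)}|\le C/\sqrt n$ with probability at least $\epsilon/2$. Chebyshev's inequality then forces $|\E_x\av{\psi_kX(t)}|\le\plog/\sqrt n$. There are at most $\Psi^2$ slow modes, so
\begin{equation}\label{modes}
n\,\E_x\|X(t)^-\|_2^2\le\plog,\qquad t\in[t_0,5T].
\end{equation}

\emph{Step 3: the entropy drops quickly.} Condition $X(t_2)$ to be liquid, and run the modified process from this law. In this step, densities and entropies refer to the modified process. Lemma \ref{flatten} produces a flat density $g$ after a time $o(T)$. Each of the two conditionings multiplies probabilities by at most $2$, and the two processes agree with overwhelming probability. So \eqref{modes} implies that $f=g_s$ satisfies $n\,\E_f\|X^-\|_2^2\le\plog$ for every $s\le T$.

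We bound $V(f)$ for such $f$. Take $Q=Q_{1/(\lambda\ell)}$ in Lemma \ref{twoscale}(3). Then $e_Q\le e/(\lambda\ell)$ and $e_Q(w)\ge\frac12\|w-w^-\|_2^2$. With \eqref{micro}, this gives
\[
n\,\E^\flat\|w-w^-\|_2^2\le\frac{C\,\cI(f)}{\lambda\ell}+\frac{CV(f)}{\ell^2}+\plog.
\]
For the slow part, $\|w^-\|_2^2=\av{w^-X^-}-\av{w^-(X-\Pi X)}$, so
\[
\|w^-\|_2^2\le\|X^-\|_2^2+2|\av{w^-(X-\Pi X)}|.
\]
By \eqref{slow}, $\|w^-\|_\infty\le\Psi$ on $\cF$. Lemma \ref{twoscale}(2) with $\theta=w^-/\Psi$ therefore gives
\[
n\,\E^\flat\|w^-\|_2^2\le2\Psi\Hm(f)+\frac{CV(f)}\Psi+\plog.
\]
Add the two bounds, absorb the multiples of $V(f)$, and use \eqref{micro}. We get $V(f)\le C\cI(f)/(\lambda\ell)+\plog$. By Lemma \ref{twoscale}(1),
\[
H(g_s)\le\frac{C\,\cI(g_s)}{\lambda\ell}+\plog,\qquad s\le T.
\]

By \eqref{entropy} and Gronwall's lemma, $H(g_s)\le\plog$ at some time $s=C/\lambda=o(T)$. This density is tame, so Proposition \ref{contraction} brings its entropy to $o(1)$ in a further time $o(T)$. The two conditionings and the change of rates cost $o(1)$ in total variation. Pinsker's inequality completes the proof of Theorem \ref{main}.
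\end{proof}

It remains to verify the examples.

\begin{proof}[Proof of Examples \ref{ex1} and \ref{ex2}]
By \eqref{Scrude} and Lemma \ref{ST}, $T\ge cn^{1-\alpha}$. So if $1/\lambda=o(n^{1-\alpha}/\ell)$, then $\tdif=o(\tdis)$ and $\tdis\ge cn^{1-\alpha}$. The same two results, with some $\beta>\alpha$, give $\tdis=O(n^{1-\alpha}/\lambda)$. This proves Example \ref{ex1}.

On the torus, $n=L^d$ and $\lambda=(1-\cos(2\pi/L))/d$. Hence $\tdif\sim d^2L^2\log L/(4\pi^2D)$. The classical Sobolev inequality states that $S_\beta=O(L^2)$ for $\beta\in(0,1)$ with $\beta\ge1-2/d$.

If $\alpha>1-2/d$, we choose such a $\beta<\alpha$, and Lemma \ref{ST} gives $\tdis=O(L^2)=o(\tdif)$. If $\alpha=1-2/d$, it gives $\tdis=O(L^2\log L)$. If $\alpha<1-2/d$, Example \ref{ex1} applies. In that case, take $\alpha<\beta\le\min(1-2/d,2\alpha/p)$. Comparing norms, $S_\beta\le n^{1-2/d-\beta}S_{1-2/d}=O(n^{1-\beta})$. So $\tdis=O(n^{1-\alpha})$ by Lemma \ref{ST}.
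\end{proof}

\end{document}
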